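# Exact weak-disorder localization length and eigenstate shape in long-ranged 1D tight-binding models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the typical eigenstates of a ring of $N$ sites with Gaussian site energies of variance $\sigma^2$ and non-random hopping $J|i-j|^{-\alpha}$, in the limit of weak disorder and for every $\alpha>0$. They are governed by one length, $\xi=2v^2/\sigma^2$, where $v$ is the group velocity. A typical eigenstate remains a Bloch wave if and only if $N\sigma^2\to0$. If $N\sigma^2\to\infty$, however fast, its density on the scale $\xi$ converges in law to a multiple of $e^{2\mathcal B(t)-2|t|}$, with $\mathcal B$ a Brownian motion. The proof includes non-summable hopping. At $\alpha=1$, where a perturbative criterion had predicted that all states are extended, all but a vanishing fraction are localized, with $\xi=2(J/\sigma)^2\cot^2(K/2)$ at wave number $K$.

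## I. INTRODUCTION

Since the work of Anderson [1] and of Mott and Twose [2], the chain with nearest-neighbor hopping has become the best understood example of localization. Its localization length at weak disorder is given by Thouless' formula [3]. Kritchevski, Valkó and Virág [4] found the diffusion limit of its transfer matrices. Rifkind and Virág [5] showed that, in chains of length comparable to the localization length, the eigenstates are exponentials of Brownian motion with drift. Dumaz and Labbé [6] obtained this shape in long continuum samples.

Much less is established for hopping $J|i-j|^{-\alpha}$. Akhanjee [7] compared the matrix elements of the disorder, of size $\sigma/\sqrt N$, with a level spacing of the clean ring, for integer $\alpha$. He concluded that at weak disorder all states are extended for $\alpha=1$ and localized for $\alpha>1$. At the band edge, the same kind of comparison singles out $\alpha=3/2$ [8]. Numerical and heuristic work indicates that the bulk states are localized, with power-law tails, even for $\alpha<1$ [9,10]. Sepehrinia [11] derived $\xi=2v^2/\sigma^2$ by a formal expansion for finite-range hopping and extrapolated it to $\alpha>1$. For $\alpha\le1$ his series for $v$ diverges, which he read as a failure of exponential localization.

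On the rigorous side, pure point spectrum is known at strong disorder for $\alpha>1$ [12], and at any disorder for $\alpha>8$ [13]. Jiang and Shi [14] recently reached $\alpha>3/2$ for uniformly distributed site energies. These theorems give no weak-disorder localization length or eigenstate shape, and none covers $\alpha\le1$.

In this article we prove the formula $\xi=2v^2/\sigma^2$, and find the limiting law of the eigenstates, for every $\alpha>0$ and uniformly in the system size. We first reduce rings of size $O(\sigma^{-2})$ to a nearest-neighbor problem. We then show that enlarging the ring does not change the states already found. This second step is the delicate one, since at $\alpha=1$ the coupling between length scales is only just summable.

Several ingredients come from earlier work. Inverting the hopping operator is the idea behind the duality of Refs. [9,10]. Barriers go back to Refs. [13,15], and averaging over a coupling constant to Ref. [16]. Reference [14] also combines a Laplace factorization across cuts with the resolvent bound of Ref. [17]. Our barriers are typical stretches of the sample rather than rare ones, which is what preserves the scale $\sigma^{-2}$.

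## II. THE CLEAN DISPERSION AND ITS INVERSE

Let $H_0$ act on the plane wave of wave number $K\in2\pi\mathbb Z/N$ as multiplication by

$$\varepsilon(K)=2J\sum_{n\ge1}\frac{\cos nK}{n^\alpha},\qquad J>0. \tag{2.1}$$

Up to an immaterial sign, this is the dispersion of Ref. [7]. For $\alpha\le1$ the series diverges at $K=0$, and we give that single mode any finite energy $\varepsilon(0)\ge\varepsilon(2\pi/N)$.

Write $n^{-\alpha}$ as a Laplace integral and put $J_\alpha=J/\Gamma(\alpha)$. Then $\varepsilon(K)=f(\cos K)$, where

$$f(w)=J_\alpha\int_0^\infty\kappa^{\alpha-1}\Big(\frac{\sinh\kappa}{\cosh\kappa-w}-1\Big)d\kappa. \tag{2.2}$$

The function $f$ maps the upper half-plane into itself and increases from $-\infty$ on $(-\infty,1)$. On the cut, $\operatorname{Im}f(\cosh\kappa+i0)=\pi J_\alpha\kappa^{\alpha-1}$. In particular the velocity $v(K)=-\varepsilon'(K)$ is finite and positive on $(0,\pi)$ for every $\alpha>0$.

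For $E=f(w_E)$ with $w_E<1$, the Herglotz representation of $-1/(f-E)$ gives

$$\frac1{f(w)-E}=\frac1{f'(w_E)(w-w_E)}-\int_0^\infty\frac{\nu_E(\kappa)\sinh\kappa}{\cosh\kappa-w}\,d\kappa,\qquad \nu_E(\kappa)=\frac{J_\alpha\kappa^{\alpha-1}}{|f(\cosh\kappa+i0)-E|^2}. \tag{2.3}$$

There is no constant term, because the left side vanishes at $-\infty$. The left side stays bounded as $w\uparrow1$, so there is no atom at $1$ and the integral converges there. At $w=\cos p$, the factor $\sinh\kappa/(\cosh\kappa-w)$ is the Fourier transform of $e^{-\kappa|x|}$. We use Eq. (2.3) at two energies.

*Inside the band.* For $E=\varepsilon(K)$ it gives

$$(H_0-E)^{-1}=h^{-1}+R,\qquad (h\phi)(x)=\frac{v}{2\sin K}\big[\phi(x+1)+\phi(x-1)-2\cos K\,\phi(x)\big]. \tag{2.4}$$

Here $R$ is the periodization of a summable even kernel, plus a zero-mode constant $o(1/N)$.

*Below the band.* Take $E_*=\varepsilon(\pi)-1$. On $\mathbb Z$, the convolution $S$ with symbol $(\varepsilon-E_*)^{-1}$ satisfies $0<S\le1$, and

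$$S(x)=\int q^{|x|}\nu(dq),\qquad \int|q|^d\,d|\nu|\le C\omega(d),\qquad \omega(d)=\frac1{d\ln^2(d+2)}\quad(d\ge\tfrac12). \tag{2.5}$$

The finite signed measure $\nu$ has one atom in $(-1,0)$, coming from the pole, and a continuous part on $q=e^{-\kappa}$. The bound follows from $\nu_{E_*}(\kappa)\le C/\ln^2\kappa$ for small $\kappa$, which we check in three cases.

- For $\alpha<1$, the imaginary part of $f$ gives $\nu_{E_*}\le C\kappa^{1-\alpha}$.
- For $\alpha=1$, we have $f(w)=-J\ln(2-2w)$.
- For $\alpha>1$, the polylogarithm gives $f(\cosh\kappa+i0)\to2J\zeta(\alpha)>E_*$, so $\nu_{E_*}\le C\kappa^{\alpha-1}$.

On the ring, $S_N=(H_0-E_*)^{-1}$ has kernel $\sum_jS(x+jN)+\theta_N/N$, with $0\le\theta_N\le C/\ln N$.

## III. CONVERGENCE OF THE RESOLVENT IN THE PRESENCE OF DISORDER

### A. The model

Let $H=H_0+V$, where the site energies $V_x$ are independent centered Gaussians of variance $\sigma^2$. The spectrum is almost surely simple. Choose one of the $N$ normalized eigenvectors $\psi$ uniformly at random, and then a site $x_0$ with probability $\psi(x_0)^2$. Define $K\in(0,\pi)$ by setting $\varepsilon(K)$ equal to the eigenvalue, with $K=\pi/2$ if there is no solution. Put

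$$\xi(K)=2v(K)^2/\sigma^2. \tag{3.1}$$

Let $O_\Theta$ be the rotation of the plane by $\Theta$, let $\mathsf j=O_{\pi/2}$, and let $\mathsf s_1,\mathsf s_3$ be the real Pauli matrices. With independent Brownian motions $\mathcal B_i$, define $T_t\in SL_2(\mathbb R)$ by the Itô equation

$$dT=\big(\sqrt2\,\mathsf j\,d\mathcal B_0+\mathsf s_1d\mathcal B_1+\mathsf s_3d\mathcal B_2\big)T,\qquad T_0=1. \tag{3.2}$$

**Theorem.** *Fix $\alpha>0$, and let $\sigma\to0$ and $N\to\infty$.*

*(a) If $N\sigma^2\to0$, the distance from $\psi$ to the nearest Bloch doublet $\operatorname{span}\{\cos px,\sin px\}$, $p\in2\pi\mathbb Z/N$, tends to zero in probability.*

*(b) If $N\sigma^2$ has a finite positive limit, then $K$ and the measure $\sum_x\psi(x)^2\delta_{(x-x_0)/N}$ on $\mathbb R/\mathbb Z$ converge jointly in law. In the limit $K$ is uniform on $(0,\pi)$. Given $K$, the measure has density proportional to $|T_{\tau u}e|^2$, $0\le u<1$. Here $\tau=\lim N/\xi(K)$, and $e$ is one of the two directions with $|T_\tau e|=|e|$, each taken with probability $1/2$. This density is almost surely not constant.*

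*(c) If $N\sigma^2\to\infty$ at any rate, then, with $x-x_0$ taken in $(-N/2,N/2]$,*

$$\sum_x\psi(x)^2\,\delta_{(x-x_0)/\xi(K)}\ \Longrightarrow\ \frac{e^{2\mathcal B(t)-2|t|}\,dt}{\int_{\mathbb R}e^{2\mathcal B(u)-2|u|}\,du} \tag{3.3}$$

*jointly with $K$. In the limit $K$ is uniform, and $\mathcal B$ is an independent two-sided Brownian motion with $\mathcal B(0)=0$.*

Measures carry the topology of weak convergence. The limit in (3.3) is the shape of Ref. [5], in units where the amplitude decays at rate one. Part (c) is the main result.

For the proof, fix a compact interval $I$ inside the band and let $G=(H-E)^{-1}$. The energy $E=\varepsilon(K)$ is now uniform on $I$ and independent of $V$. Probabilities refer to the pair $(E,V)$, and $\mathbb E_V$ averages over $V$ alone. Constants may depend on $\alpha$, $J$ and $I$.

### B. Scaling the resolvent on short rings

Suppose that $N\sigma^2$ has a finite limit. We compare $G$ with the nearest-neighbor resolvent

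$$g=(h+\tilde V)^{-1},\qquad \tilde V=V-\sigma^2R(0).$$

Put $n_x=(\cos Kx,\sin Kx)^T$ and write $\phi(x)=n_x\cdot z_x=n_x\cdot z_{x+1}$. The equation $(h+\tilde V)\phi=\varphi$ becomes

$$z_{x+1}=\Big(1-\frac{2\tilde V_x}{v}\,\mathsf j\,n_xn_x^T\Big)z_x+\frac2v\varphi(x)\,\mathsf j\,n_x. \tag{3.4}$$

Periodicity reads $z_0=O_\Theta z_N$, with $\Theta=-KN$. Let $T_t$ denote, for the moment, the product of the first $t\xi$ matrices in Eq. (3.4). Set $\tau=N/\xi$, $\mathcal M=O_\Theta T_\tau$ and $\mathcal P=(1-\mathcal M)^{-1}$. Using $T^{-1}\mathsf j=\mathsf jT^T$, we find for $0\le x,y<N$

$$g(x,y)=\frac2v\,n_x^T\,\mathcal G(x/\xi,y/\xi)\,n_y,\qquad \mathcal G(t,t')=T_t\,(\mathcal P-1_{t\le t'})\,\mathsf j\,T_{t'}^T. \tag{3.5}$$

Now $2\mathsf j\,n_xn_x^T=\mathsf j+\mathsf s_1\cos2Kx-\mathsf s_3\sin2Kx$, and $\xi\sigma^2/v^2=2$. For $K\ne\pi/2$, the diffusion approximation for martingale recursions ([18], Theorem 7.4.1) shows, as in Ref. [4], that $T$ converges locally uniformly in law. The limit solves Eq. (3.2) with an added constant drift $\gamma\,\mathsf jT\,dt$.

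Passing to $O_{-\gamma t}T_t$ removes this drift and changes no norm $|T_te|$, so we keep the notation $T$. By the Riemann–Lebesgue lemma in $K$, the angle $\Theta$ becomes uniform modulo $2\pi$ and independent of $(K,T)$. Hence $\mathcal P$ is bounded in probability.

By Itô's formula, for any fixed unit vector $e$,

$$\ln|T_te|=t+\text{a standard Brownian motion}. \tag{3.6}$$

The same holds for the flow run backward, since inverting a step in Eq. (3.4) only reverses the sign of $\tilde V_x$.

We also have $\mathcal P=(1-\mathcal M^{-1})/(2-\operatorname{tr}\mathcal M)$ and, for an angle $\Theta_0$ determined by $T_\tau$,

$$\operatorname{tr}\mathcal M=(\|T_\tau\|+\|T_\tau\|^{-1})\cos(\Theta+\Theta_0). \tag{3.7}$$

Since $\|T_t\mathcal M^{-1}\|=\|T_\tau T_t^{-1}\|$, Eqs. (3.6) and (3.7) give, in probability as $\tau\to\infty$,

$$\|T_t\mathcal P\|\le\exp\big[-\min(t,\tau-t)+o(\tau)\big]. \tag{3.8}$$

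**Lemma 1.** *If $N\sigma^2$ has a finite limit, then $\max_{x,y}|G(x,y)-R(x-y)-g(x,y)|\to0$ in probability. In particular $\|G-g\|=o(N)$.*

*Proof.* Let $\mathcal D=(1+RV)^{-1}$ and $W=V\mathcal D$. Equation (2.4) gives the identity

$$G=\mathcal DR+\mathcal D(h+W)^{-1}\mathcal D^T.$$

With probability tending to one, $\max|V_x|\le\sigma^{0.9}$, so $\mathcal D-1$ is $O(\sigma^{0.9})$ as an operator on $\ell^\infty$. It therefore suffices to compare $(h+W)^{-1}$ with $g$ entry by entry.

The symmetric matrix $Z=W-\tilde V$ equals $\sigma^2R(0)-VRV$, up to a remainder whose entries have absolute sum $O(N\sigma^{2.7})\to0$. Split the ring into $j$ equal arcs. In probability:

1. The sum $\sum|Z_{xy}|$ is $O(1)$, and the rows in any one arc contribute at most $C/j+o(1)$. This follows from $2|V_xV_y|\le V_x^2+V_y^2$ and the law of large numbers.
2. For deterministic vectors $a,a'$ with bounded entries, $\langle a,Za'\rangle\to0$. Indeed, the quadratic part is centered and has variance $O(N\sigma^4)$.

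By Eq. (3.5), on every arc not containing $x$ the function $g(x,\cdot)$ lies within $\eta_j$ of a combination of $\cos Ky$ and $\sin Ky$ with bounded constant coefficients. Here $\eta_j\to0$ uniformly in $x$ as $\sigma\to0$ and then $j\to\infty$. Apply property 2 to these combinations, and property 1 to the errors and the exceptional arcs. This gives $\max|(gZg)(x,y)|\to0$.

It follows that on $\ell^\infty$ the operator $gZ$ is bounded and $(gZ)^2\to0$. Thus $(1+gZ)^{-1}$ is bounded, and

$$(h+W)^{-1}-g=-(1+gZ)^{-1}gZg$$

tends to zero entrywise, uniformly. ∎

### C. The perturbative regime

If $N\sigma^2\to0$, then $T_t\to1$ on the whole ring. Lemma 1 and Eq. (3.5) give $\|G-(H_0-E)^{-1}\|=o(N)$ in probability.

The clean doublets in $I$ are separated by at least $c_0/N$. To each attach the energies lying between $c_0/8N$ and $c_0/4N$ above it. At these energies the doublet is an eigenspace of $(H_0-E)^{-1}/N$ separated from the others by a fixed gap.

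With probability tending to one, all but $o(N)$ of these windows contain an energy at which the norm difference is $o(N)$. For each such doublet, $H$ has two eigenvectors within $o(1)$ of it. Letting $I$ exhaust the band proves part (a).

## IV. SCALING BEYOND THE ONSET OF LOCALIZATION

### A. Cuts and barriers

Put $U=V+E_*-E$, so that $H-E=S_N^{-1}+U$. We work with

$$\Gamma_N=(S_N+U^{-1})^{-1}=U-UGU,\qquad G=S_N\Gamma_NU^{-1}. \tag{4.1}$$

Extend $V$ independently to $\mathbb Z$. For a finite interval $\Lambda$, let $\chi_\Lambda$ be its indicator and $S_\Lambda$ the restriction of $S$. Define $\Gamma_\Lambda=(S_\Lambda+U^{-1})^{-1}$ on $\Lambda$, extended by zero. It also has the form $U-UGU$, with $G$ now the resolvent of $S_\Lambda^{-1}+E_*+V$.

Write $\|\cdot\|_2$ for the Hilbert–Schmidt norm. Lemma 3.1 of Ref. [17] states that, for self-adjoint $H$ and Hilbert–Schmidt $A,A'$,

$$\big|\{E:\|A(H-E)^{-1}A'\|_2>t\}\big|\le C\|A\|_2\|A'\|_2/t,$$

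with a universal constant.

Fix $r=0.95$. Call a nonnegative random variable *tame* if its $r$th moment is bounded independently of $\sigma$ and of all lengths. The letter $Y$ denotes tame variables, which may change from line to line. Apply the quoted lemma at fixed $V$ to $A$, $AV$, $A'$ and $VA'$. For deterministic $A,A'$ and any of the operators $\Gamma$ above, this gives

$$\|A\Gamma A'\|\le Y\|A\|_2\|A'\|_2. \tag{4.2}$$

A *cut* $c$ is a half-integer. Let $\bar\nu=|q||\nu|$, and define $A_c:\ell^2(\mathbb Z)\to L^2(\bar\nu)\oplus L^2(\bar\nu)$ as follows. It sends $\delta_x$ to the function $q^{|x-c|-1/2}$, placed in the first summand if $x<c$ and in the second if $x>c$. Let $\Xi$ exchange the summands and multiply by the sign of $q\nu$. By Eq. (2.5), $A_c^*\Xi A_c$ is exactly the part of $S$ that crosses $c$, and

$$\|A_c\delta_x\|^2\le C\omega(|x-c|),\qquad\|A_c\|_2\le C. \tag{4.3}$$

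To control far fields, define for $\phi$ supported in $|x|\le2L$

$$Q_L\phi=\Big(\phi,\ \big(\textstyle\sum_x(x/4L)^j\phi(x)\big)_{j\ge0}\Big).$$

Then $\|Q_L\delta_x\|^2\le3$, and $\|Q_L\phi\|$ decreases as $L$ grows. A Taylor expansion gives

$$\Big|\sum_xe^{-\kappa(d\mp x)}\phi(x)\Big|\le e^{-\kappa(d-4L)}\|Q_L\phi\|.$$

The atom of $\nu$ is exponentially small at large distance and is controlled by $\|\phi\|$. Hence, for $|c|,|x|\ge8L$,

$$\|A_c\phi\|\le C\omega(|c|)^{1/2}\|Q_L\phi\|,\qquad|(S\phi)(x)|\le C\omega(|x|)\|Q_L\phi\|. \tag{4.4}$$

Identify a ring of size $N\ge16L$ with $(-N/2,N/2]$. Summing Eq. (4.4) over the periodic images gives $S_N\phi=S\phi+\mathcal WQ_L\phi$ there, with a deterministic $\mathcal W$ satisfying $\|\mathcal W\|_2\le C/(\sqrt N\ln N)$. For an interval $D\subset[-2L,2L]$, the resolvent identity becomes

$$\Gamma_D=\Gamma_N\chi_D+\Gamma_N\Big(\sum_{b\in\partial D}A_b^*\Xi A_b+\mathcal WQ_L\Big)\Gamma_D. \tag{4.5}$$

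We measure the strength of a barrier by

$$X_\ell(c)=\max\|A_{c'}\Gamma_DA_c^*\|.$$

The maximum is over $D\in\{(c-\ell,c),\,(c,c+\ell),\,(c-\ell,c+\ell)\}$ and over the endpoints $c'\ne c$ of $D$. This variable is tame, and it depends only on $E$ and on the site energies within distance $\ell$ of $c$.

Call $c$ *$\ell$-admissible* in $\Lambda$ if $D=\Lambda\cap(c-\ell,c+\ell)$ is one of these three intervals.

**Lemma 2.** *(i) Let $c$ be $\ell$-admissible in $\Lambda$, and let $\lambda^2\ge\sum_{\ell\le d\le|\Lambda|}\omega(d)$. For deterministic $A$,*

$$\|A\Gamma_\Lambda A_c^*\|\le Y\big[\|A\chi_D\|_2+\|A\|_2(\lambda+X_\ell(c))\big].$$

*(ii) Let $c_i$ be $\ell_i$-admissible, with $\ell_i\le|c_1-c_2|/4$, for $i=1,2$. Let $\lambda\le C$ satisfy the condition in (i) for both $\ell_i$, and let $\lambda^4\ge\ell_i\,\omega(|c_1-c_2|/2)$. Then*

$$\|A_{c_2}\Gamma_\Lambda A_{c_1}^*\|\le Y(\lambda+X_{\ell_1}(c_1))(\lambda+X_{\ell_2}(c_2)).$$

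*Proof.* The resolvent identity gives $\Gamma_\Lambda A_c^*=\Gamma_DA_c^*+\Gamma_\Lambda F$, where

$$F=\chi_{\Lambda\setminus D}A_c^*-\sum_{c'\in\partial D\setminus\{c\}}A_{c'}^*\Xi\,(A_{c'}\Gamma_DA_c^*).$$

We have $\|\chi_{\Lambda\setminus D}A_c^*\|_2\le C\lambda$, and each factor in parentheses has norm at most $X_\ell(c)$. So Eq. (4.2) gives (i).

Applying the identity at both cuts,

$$A_{c_2}\Gamma_\Lambda A_{c_1}^*=A_{c_2}\Gamma_{D_1}A_{c_1}^*+A_{c_2}\Gamma_{D_2}F_1+F_2^*\Gamma_\Lambda F_1.$$

The last term obeys the stated bound by Eq. (4.2). In the first two, an operator $A_b$ is restricted to an interval at distance at least $|c_1-c_2|/2$ from $b$. By Eq. (4.3) they total at most $Y\lambda^2(1+X_{\ell_1}(c_1))$, which obeys the same bound. ∎

### B. Barriers on every scale

Fix the constants $s=r/21$ and $m=\lceil40/s\rceil$. For a large parameter $M$, set

$$\ell_0=\lfloor M\sigma^{-2}\rfloor,\qquad L_0=4m\ell_0,\qquad N_0=16L_0,\qquad n_0=\ln\ell_0.$$

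The *double limit* means $\sigma\to0$ followed by $M\to\infty$.

**Lemma 3.** *In the double limit, $\sqrt M\,X_{\ell_0}(c)\to0$ in probability.*

*Proof.* First take cuts $b,b'$ with $\ell_0/3\le|b-b'|\le2\ell_0$ on the ring of size $N_0$. We claim that, for some $c_1>0$ and with probability tending to one,

$$\|A_b\Gamma_{N_0}A_{b'}^*\|\le e^{-c_1M}. \tag{4.6}$$

Truncate each $A$ to the sites within distance $d$ of its cut. By Eqs. (4.2) and (4.3), the error tends to zero as $d\to\infty$, uniformly in $\sigma$.

At fixed $d$, Eq. (4.1) and Lemma 1 replace the remaining entries of $\Gamma_{N_0}$ by $-(E-E_*)^2(2/v)\,n_x^T\mathcal Gn_y$, with $\mathcal G$ evaluated at the two cuts. The truncated operators map $e^{\pm iKx}$ to vectors bounded uniformly in $d$, because $|1-qe^{iK}|\ge\sin K$. Placing the origin next to $b'$ and using Eq. (3.8) proves (4.6).

By symmetry we may now take $c=1/2$ and $c'=c+\ell_0$. Put $c''=c+\lfloor\ell_0/2\rfloor$ and insert Eq. (4.5) in $A_{c''}\Gamma_DA_c^*$. The term containing $\mathcal W$ tends to zero with $\sigma$. So does the error from replacing $\chi_DA_c^*$ by $A_c^*$, or by its restriction to one summand. Each remaining term contains a factor of the form (4.6). Therefore

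$$\|A_{c''}\Gamma_DA_c^*\|\le Ye^{-c_1M}+o(1).$$

Finally let $D'=(c'',c')$. The resolvent identity on $D'$ gives

$$\|A_{c'}\Gamma_DA_c^*\|\le\|A_{c'}\chi_{D\setminus D'}\Gamma_DA_c^*\|+\|A_{c'}\Gamma_{D'}A_c^*\|+\|A_{c'}\Gamma_{D'}A_{c''}^*\|\,\|A_{c''}\Gamma_DA_c^*\|.$$

The first two terms are at most $Y/n_0$ by Eqs. (4.2) and (4.3), and the first factor of the third is tame. ∎

Define larger barrier lengths $\ell_k=8^{k^2}\ell_0$, and write $X_k=X_{\ell_k}$. Let $\|\cdot\|_{(p)}=(\mathbb E_V|\cdot|^p)^{1/p}$, which is a function of $E$.

**Lemma 4.** *For every $\eta>0$, the measure of the set of $E\in I$ on which*

$$\|X_k\|_{(s)}\le\eta\,(k+1)^{-1.6}\quad\text{for all }k\ge0 \tag{4.7}$$

*fails tends to zero in the double limit.*

*Proof.* We have

$$\sum_{\ell_k\le d\le2\ell_{k+1}}\omega(d)\le\frac{C(k+1)}{(n_0+k^2)^2},\qquad \ell_k\,\omega(\ell_{k+1}/2)\le\frac{C8^{-2k}}{n_0^2}.$$

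So Lemma 2(ii) applies with $\lambda_k^2=Cn_0^{-0.05}(k+1)^{-2.9}$, and gives

$$X_{k+1}(c)\le Y_k\,(\lambda_k+X_k(c))\sum_\pm(\lambda_k+X_k(c\pm\ell_{k+1})).$$

At fixed $E$ the last two factors are independent.

Since $1.1r>1$, Markov's inequality shows that outside a set of energies of measure $O(C_0^{-r})$,

$$\|Y_k\|_{(r)},\ \|X_k\|_{(r)}\le C_0(k+1)^{1.1}\quad\text{for all }k.$$

Let $x_k=\|X_k\|_{(s)}$. Use Hölder's inequality with $1/s=1/r+20/r$, then independence, and then the interpolation bound $\|X\|_{(r/20)}\le\|X\|_{(s)}^{0.95}\|X\|_{(r)}^{0.05}$. The result is

$$x_{k+1}\le CC_0\,n_0^{-0.05}(k+1)^{-1.8}+CC_0^{1.1}(k+1)^{1.21}x_k^{1.9}.$$

If $x_k\le\eta(k+1)^{-1.6}$, the second term is at most $CC_0^{1.1}\eta^{1.9}(k+1)^{-1.83}$. The induction therefore closes when $\eta$ is small in terms of $C_0$, and $n_0$ is large.

It starts because Lemma 3 and tameness imply $x_0\to0$ in measure. Since $C_0$ is arbitrary and $\eta$ may be decreased, the lemma follows. ∎

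### C. Enlarging the ring

Write $G_N$ for the resolvent on the ring $(-N/2,N/2]$, extended by zero. All rings use the same site energies.

**Lemma 5.** *Let $B\subset[0,\sigma^{-2}]$ be an interval. In the double limit, in probability and uniformly in $N\ge N_0$,*

$$\sigma^2\|(G_N-G_{N_0})\chi_B\|\to0,\qquad\sigma^2\|\chi_{\{|x|>4L_0\}}G_N\chi_B\|\to0.$$

*Proof.* **Choice of cuts.** Put $L_n=8^nL_0$ and $\rho_n=(n+1)^{-3/4}$. Let $k=k(n)$ be the largest integer with $8^{k^2}\le8^n/(n+1)^2$. Then $(k+1)^2\asymp n+1$, and

$$\frac{\ell_k}{L_n}\le\frac1{4m(n+1)^2},\qquad\sum_{\ell_k\le d\le4L_{n+1}}\omega(d)\le\frac{C\sqrt{n+1}}{(n_0+n)^2}\le C\rho_n^2. \tag{4.8}$$

Consider the $m$ candidate cuts $c=L_n+(2i-1)\ell_k+\frac12$, $i=1,\dots,m$. They lie in $[L_n,2L_n]$, and their $\ell_k$-neighborhoods are disjoint. Let $c_n$ be the first candidate with $X_k(\pm c_n)\le\rho_n$.

At an energy satisfying (4.7), each candidate fails with probability at most $2(C\eta)^s(n+1)^{-s/20}$, independently of the others. The $m$th powers of these bounds sum over $n$ to $O(\eta^{40})$. Hence all the $c_n$ exist with probability tending to one.

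**Recursion.** Let $\Lambda_n=(-c_n,c_n)$. For a unit vector $\phi$ supported in $B$, put

$$u_n=\Gamma_{\Lambda_n}\phi,\qquad b_n=\sum_\pm\|A_{\pm c_n}u_n\|,\qquad p_n=\|Q_{L_n}u_n\|.$$

The resolvent identity reads

$$u_{n+1}-u_n=-\Gamma_{\Lambda_{n+1}}\sum_\pm A_{\pm c_n}^*\Xi A_{\pm c_n}u_n.$$

By Eq. (4.8) and $\ell_{k(n+1)}\omega(L_n)\le C\rho_n^4$, both parts of Lemma 2 apply with $\lambda=C\rho_n$. The cuts are random, but we may sum the tame factors over the $m^2$ possible pairs $(c_n,c_{n+1})$. Together with Eq. (4.4), this gives

$$\|Q_{L_{n+1}}(u_{n+1}-u_n)\|\le Y_n\rho_n\sqrt{L_n}\,b_n,\qquad b_{n+1}\le C\omega(L_n)^{1/2}p_n+Y_n\rho_n^2b_n, \tag{4.9}$$

where $Y_n$ is tame and does not depend on $\phi$.

Set $\delta=n_0^{-1/4}$, so that $L_n\omega(L_n)\le C\delta^2\rho_n^2$, and set $y_n=\sqrt{L_n}\,b_n/\rho_n$. Then

$$y_{n+1}\le C_1\delta p_n+Y_n\rho_n^2y_n,\qquad p_{n+1}\le p_n+Y_n\rho_n^2y_n.$$

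After enlarging $Y_n$ by a constant factor, $P_n=\max(y_n,C_1\delta p_n)$ satisfies $P_{n+1}\le(1+Y_n\rho_n^2)P_n$. The sum $\Upsilon=\sum_nY_n\rho_n^2$ is tame, since $3r/2>1$. Consequently

$$P_n\le e^\Upsilon P_0,\qquad\sum_n\|u_{n+1}-u_n\|\le\Upsilon e^\Upsilon P_0. \tag{4.10}$$

At the initial scale, Lemma 2(i) with $\lambda=C/n_0$, and Eq. (4.2), give

$$\sigma^2P_0\le Y\sqrt M\,\big(\delta+X_0(c_0)+X_0(-c_0)\big).$$

This tends to zero by Lemma 3.

**Closing the ring.** Take the largest $n$ with $16L_n\le N$. Equations (4.5) and (4.2) give

$$\|\Gamma_N\phi-u_n\|\le Y\big(\sqrt N\,b_n+p_n/\ln N\big)\le YP_n.$$

With Eq. (4.10), we obtain $\sigma^2\|(\Gamma_N-\Gamma_{\Lambda_0})\chi_B\|\to0$, uniformly in $N$.

To return to $G_N$ we use Eq. (4.1). With probability tending to one $\|U^{-1}\chi_B\|\le2$, and $\sigma^2\|\Gamma_{\Lambda_0}\chi_B\|\le Y\sqrt M$. By Schur's test, both $(S_N-S)\chi_{\Lambda_0}$ and $\chi_{\{|x|>4L_0\}}S\chi_{\Lambda_0}$ have norm $O(1/n_0)$.

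Thus $G_N\chi_B$ differs by $o(\sigma^{-2})$ from $S\Gamma_{\Lambda_0}U^{-1}\chi_B$. The latter operator does not depend on $N$, and is $o(\sigma^{-2})$ beyond distance $4L_0$. ∎

### D. The localization length

It remains to pass from resolvents to eigenvectors. We treat parts (b) and (c) together.

**Averaging over a block.** Fix a small $\epsilon>0$, and let $B$ consist of the first $\lfloor\epsilon\sigma^{-2}\rfloor$ nonnegative sites.

Let $\Phi(E,\psi)\ge0$ vanish for $E\notin I$. We take it to be a bounded Lipschitz function of $E$ and of finitely many integrals of compactly supported Lipschitz functions against the measure in (b) or (c), centered at $0$. Write $\langle\Phi\rangle$ for its mean on the sampled state, centered at $x_0$.

Moving the center within $B$ changes $\Phi$ by $O(\epsilon)$. Translation invariance and $\sum_k\|\chi_B\psi_k\|^2=|B|$ therefore give

$$\langle\Phi\rangle=\frac1{|B|}\mathbb E_V\sum_k\|\chi_B\psi_k\|^2\,\Phi(E_k,\psi_k)+O(\epsilon).$$

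The mean $\bar V$ of $V$ over $B$ is independent of the orthogonal coordinates of $V$. It has a Gaussian density $\varrho$ of variance $\sigma^2/|B|$. Since $\partial E_k/\partial\bar V=\|\chi_B\psi_k\|^2$, we may change variables from $\bar V$ to $E_k$ on each analytic branch. This produces an integral over $E$ of a sum over all values of $\bar V$ at which $E$ is an eigenvalue.

One such value is explicit. Let $\mu$ be the eigenvalue of largest modulus of $\chi_BG\chi_B$, and let $u$ be the image under $G$ of its eigenvector. Then $(H-\mu^{-1}\chi_B)u=Eu$. Keeping only this term,

$$\langle\Phi\rangle\ge\int_IdE\ \mathbb E_V\Big[\frac{\varrho(\bar V-1/\mu)}{|B|}\,\Phi\big(E,u/\|u\|\big)\Big]-O(\epsilon). \tag{4.11}$$

The weight is at most $C\epsilon^{-1/2}$. At fixed $\epsilon$ we may therefore discard events of vanishing probability, and errors $o(\sigma^{-2})$ in $G\chi_B$. By Skorokhod's theorem, we may also replace the discrete kernel $\mathcal G$ by its diffusion limit.

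**Resonances.** We show that in both regimes there are two resonant values of $\Theta$, each with an envelope $z(t)$ satisfying $|z(0)|=1$. These data are determined by $T$. If $\Delta$ is the deviation of $\Theta$ from a resonant value, the limiting kernel obeys

$$\|\Delta\,\mathcal G(t,t')+z(t)z(0)^T\|\le\eta\,|z(t)|,\qquad0\le t'\le|B|/\xi. \tag{4.12}$$

Here $\eta\to0$ in probability as $\epsilon\to0$, uniformly for $|\Delta|\le y_0\sqrt\epsilon$ with $y_0$ fixed.

*Regime (b).* Lemma 1 replaces $G$ by $g$. By Eq. (3.7), almost surely exactly two values of $\Theta$ give $\operatorname{tr}\mathcal M=2$. At each of them $\mathcal M=1+\beta\,e(\mathsf je)^T$ with $\beta\neq0$, where $e$ is one of the two unit directions with $|T_\tau e|=1$.

Nearby, $\operatorname{tr}\mathcal M=2\cos\Delta+\beta\sin\Delta$, so $\Delta\,\mathcal P\mathsf j\to-ee^T$. This proves (4.12) with $z(t)=T_te$.

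This envelope is not constant. The two directions with $|T_{\tau/2}e|=1$ depend only on the first half of the ring. For each of them, Eq. (3.6) shows that $|T_\tau e|\ne1$ almost surely.

*Regime (c).* Lemma 5 replaces $G_N$ by $G_{N_0}$. Applied with a smaller value of $M$, it also restricts $x$ to $|x|\le a\xi$. Lemma 1 then replaces $G_{N_0}$ by $g$, with $\tau=N_0/\xi\asymp M$. The limits are taken in the order $\sigma\to0$, $M\to\infty$, $a\to\infty$, $\epsilon\to0$.

Fix a unit vector $e_1$ and define

$$\zeta(t)=T_tT_{\tau/2}^{-1}e_1,\qquad e_R=\frac{\zeta(0)}{|\zeta(0)|},\qquad e_L=\frac{O_\Theta\zeta(\tau)}{|\zeta(\tau)|}.$$

The angle $\Delta$ from $e_R$ to $e_L$ equals $\Theta$ plus a function of $T$. Conservation of the Wronskian and $\mathcal P-1=O_\Theta T_\tau\mathcal P$ give, for any fixed vector $w$,

$$\det(\mathcal Pw,e_R)=\frac{\det(T_{\tau/2}\mathcal Pw,e_1)}{|\zeta(0)|},\qquad\det((\mathcal P-1)w,e_L)=\frac{\det(T_{\tau/2}\mathcal Pw,e_1)}{|\zeta(\tau)|}.$$

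Both tend to zero as $M\to\infty$, by Eqs. (3.6) and (3.8). Hence $\mathcal P$ approaches the projection onto $e_R$ along $e_L$:

$$\mathcal P\mathsf j=-\frac{e_Re_L^T}{\sin\Delta}+o(1),\qquad(\mathcal P-1)\mathsf j=-\frac{e_Le_R^T}{\sin\Delta}+o(1). \tag{4.13}$$

Insert this in Eq. (3.5). A negative site $x$ is represented there by $x+N_0$, and for such sites we use $T_\tau\mathcal P=O_\Theta^{-1}(\mathcal P-1)$. Near $\Delta=0$ we obtain (4.12) with

$$z(t)=\zeta(t)/|\zeta(0)|\quad(0\le t\le a),\qquad z(t)=\zeta(\tau+t)/|\zeta(\tau)|\quad(-a\le t<0).$$

The error $\eta$ is controlled by $|\Delta|$ and $\sup_{t'}\|T_{t'}-1\|$ alone, so it is uniform in $M$ and $a$. The second resonance is $\Delta=\pi$, where only the sign of the left half of $z$ changes.

The solution $\zeta$ runs forward and backward from $\tau/2$ through independent halves of the ring, as in the forward–backward construction of Ref. [19]. By Eq. (3.6),

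$$\ln|z(t)|=\mathcal B(t)-|t|,\qquad|t|\le a. \tag{4.14}$$

**Summing the resonances.** Put $\phi(x)=n_x\cdot z(x/\xi)$, with the same convention for negative sites. Averaging over the oscillation of $n_x$ replaces $\phi^2$ by $|z|^2/2$. In particular $\|\chi_B\phi\|^2=(1+o(1))|B|/2$.

By Eq. (4.12), $G\chi_B$ equals the rank-one operator $-(2/v\Delta)\,\phi\,(\chi_B\phi)^T$ up to a relative error $O(\eta)$ in norm. The same holds after multiplying by $\chi_B$ on the left. Therefore

$$\mu=-\frac{|B|}{v\Delta}(1+o(1)),\qquad\frac u{\|u\|}=\pm\frac\phi{\|\phi\|}+o(1).$$

Write $\Delta=\sqrt\epsilon\,y$ and $\chi=\sqrt{|B|}\,\bar V/\sigma$. The variable $\chi$ is standard normal and, in the limit, independent of $\Theta$. The weight in Eq. (4.11) becomes

$$(2\pi\epsilon)^{-1/2}\exp\big[-\tfrac12(\chi+vy+o(1))^2\big].$$

Integrate it against $d\Theta/2\pi$ over $|y|\le y_0$, then let $\epsilon\to0$ and $y_0\to\infty$. Each resonance contributes $1/(2\pi v)$. Since $|dE|=v\,dK$,

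$$\liminf\langle\Phi\rangle\ge\int_0^\pi\frac{dK}\pi\ \frac12\sum_{\text{resonances}}\mathbb E\,\Phi\big(\varepsilon(K),z\big), \tag{4.15}$$

where $\Phi$ is evaluated on the normalized density $|z|^2$.

The right side is the expectation under the probability law stated in (b) or (c). For a test function $0\le\Phi\le1$ without an energy cutoff, apply (4.15) to $\Phi$ and to $1-\Phi$, each multiplied by a cutoff in $E$. Letting the cutoff exhaust the band turns the two inequalities into convergence.

In (c) this is convergence in law for the vague topology. The limit has total mass one, so it also holds for the weak topology. The theorem is proved. ∎

**Corollary.** *For every $\alpha>0$ and $\eta>0$ there are $a,\sigma_0>0$ with the following property. For all $\sigma<\sigma_0$ and all $N$, with probability at least $1-\eta$, the sampled eigenvector has at least $1-\eta$ of its weight within distance $a\sigma^{-2}$ of $x_0$.*

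Indeed, counterexamples with $a\to\infty$ and $\sigma\to0$ would have $N\sigma^2\to\infty$, and would contradict (3.3).

For the three exponents examined in Ref. [7], Eq. (3.1) gives

$$\xi_{\alpha=1}=\frac{2J^2}{\sigma^2}\cot^2\frac K2,\qquad\xi_{\alpha=2}=\frac{2J^2}{\sigma^2}(\pi-K)^2,\qquad\xi_{\alpha=4}=\frac{J^2}{18\sigma^2}K^2(\pi-K)^2(2\pi-K)^2.$$

## V. CONCLUSION

The level spacing at wave number $K$ is $2\pi v/N$. The squared ratio of $\sigma/\sqrt N$ to this spacing is $N/(2\pi^2\xi)$. The perturbative criterion thus identifies the correct scale for every $\alpha$, provided it is applied with the local spacing. The quantity $J\ln N$ used at $\alpha=1$ in Ref. [7] is instead the height of the top of the band. The corollary shows that the conclusion drawn from it, that all states are extended, is false. Likewise, the divergence found in Ref. [11] for $\alpha\le1$ belongs to the series for $v$; the localization length itself is finite.

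The theorem concerns all but a vanishing fraction of the states as $\sigma\to0$. It does not assert pure point spectrum at fixed $\sigma$, and it leaves open the exceptional states at the band edges [8]. The length $\xi$ describes the core that carries the weight of a state, and is compatible with power-law tails at much larger distances [9].

Within this scope, the range of the hopping enters only through the group velocity. The Bloch regime, the crossover and the localized shape are the same for every $\alpha>0$.

## References

1. P. W. Anderson, Phys. Rev. **109**, 1492 (1958).
2. N. F. Mott and W. D. Twose, Adv. Phys. **10**, 107 (1961).
3. D. J. Thouless, in *Ill-Condensed Matter*, edited by R. Balian, R. Maynard and G. Toulouse (North-Holland, 1979).
4. E. Kritchevski, B. Valkó and B. Virág, Commun. Math. Phys. **314**, 775 (2012).
5. B. Rifkind and B. Virág, arXiv:1605.00118.
6. L. Dumaz and C. Labbé, arXiv:2102.09316.
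7. S. Akhanjee, *Perturbative criteria for Anderson localization in long-ranged 1D tight-binding models*, arXiv preprint (October 2008).
8. A. Rodríguez *et al.*, Phys. Rev. Lett. **90**, 027404 (2003); F. A. B. F. de Moura *et al.*, Phys. Rev. B **71**, 174203 (2005).
9. X. Deng, V. E. Kravtsov, G. V. Shlyapnikov and L. Santos, Phys. Rev. Lett. **120**, 110602 (2018).
10. P. A. Nosov, I. M. Khaymovich and V. E. Kravtsov, Phys. Rev. B **99**, 104203 (2019).
11. R. Sepehrinia, arXiv:2011.01008.
12. M. Aizenman and S. Molchanov, Commun. Math. Phys. **157**, 245 (1993); see also H. Jiang and Y. Shi, arXiv:2612.05335.
13. V. Jakšić and S. Molchanov, Rev. Math. Phys. **11**, 103 (1999).
14. H. Jiang and Y. Shi, arXiv:2611.02724.
15. B. Simon and T. Spencer, Commun. Math. Phys. **125**, 113 (1989).
16. B. Simon and T. Wolff, Commun. Pure Appl. Math. **39**, 75 (1986).
17. M. Aizenman, A. Elgart, S. Naboko, J. H. Schenker and G. Stolz, Invent. Math. **163**, 343 (2006).
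18. S. N. Ethier and T. G. Kurtz, *Markov Processes: Characterization and Convergence* (Wiley, 1986).
19. R. Ducatez, arXiv:1711.11302.
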